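# Integral Canonical Models of Shimura Varieties of Arbitrary Type

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We show that Shimura varieties of every type have quasi-projective integral canonical models at every prime and every parahoric level, as conjectured by Pappas and Rapoport.

**MSC 2020:** 11G18, 14F30, 14G35, 14G45.

**Key words:** Shimura varieties, integral models, shtukas, Igusa stacks, semiampleness.

**Contents.** §1. Introduction. §2. Preliminaries. §3. The Hodge–Tate period map and the basic locus. §4. The fibre product formula. §5. The points of characteristic $p$. §6. Semiampleness. §7. The existence of integral canonical models.

## §1. Introduction

**1.0.** Let $(G,X)$ be a Shimura pair and let $E$ be the completion of its reflex field at a prime above $p$. Let $k$ be an algebraic closure of the residue field of $E$. Vasiu's theorem [Va, Theorem 2] provides smooth quasi-projective integral canonical models under three hypotheses: $(G,X)$ is of preabelian type, $p\ge5$, and the level at $p$ is hyperspecial, so that $G$ is unramified at $p$. We remove all three.

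At other levels the models are usually singular, and the extension property of [Va] is replaced by the axioms of Pappas and Rapoport [PR1, 4.2.2]. As they do, we assume throughout that the center of $G$ has the same split rank over $\mathbb Q$ and over $\mathbb R$.

Let $\mathcal G$ be a parahoric model of $G_{\mathbb Q_p}$, let $K_p=\mathcal G(\mathbb Z_p)$, and let $K=K_pK^p$ with $K^p$ sufficiently small. An *integral canonical model* is a system of normal flat $O_E$-models $\mathcal S_K$ of the varieties $\mathrm{Sh}_K(G,X)_E$, with finite étale transition maps, satisfying three conditions.

(a) For each discrete valuation ring $R$ of mixed characteristic over $O_E$, we have $\varprojlim\mathcal S_K(R)=\varprojlim\mathcal S_K(R[1/p])$.

(b) The canonical $\mathcal G$-shtuka on the generic fibre extends to $\mathcal S_K$.

(c) For $z\in\mathcal S_K(k)$, the v-sheaf of the completion of $\mathcal S_K$ at $z$, with its shtuka, is isomorphic to the corresponding formal neighbourhood $\widehat{\mathcal M}_z$ in an integral local Shimura variety.

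Such a system is unique [PR1, 4.2.4]. Its existence is the Pappas–Rapoport conjecture.

At hyperspecial level, the abelian type was settled at all primes in [Ki] and [KM], and the preabelian type for $p>2$ in [MY]. Bakker, Shankar and Tsimerman [BST] treat every type outside an unspecified finite set of primes. Using work of Takaya, [MY] passes from these cases to parahoric subgroups of hyperspecial subgroups. For arbitrary parahoric subgroups, the conjecture is proved for the Hodge type in [PR1] and [DHKZ1], and for the abelian type with $p>2$ in [DY]. These results do not cover, for instance, type $E_7$ at a ramified prime.

**1.1.** Our starting point is the following result, proved in §4. The notation is explained in §2.

**Theorem 0.** *For every $(G,X)$ and every $p$ there is a v-stack $\mathrm{Igs}^*$ over $\mathrm{Bun}_G$ such that the Baily–Borel compactification of infinite level at $p$ is $\mathrm{Igs}^*\times_{\mathrm{Bun}_G}\mathrm{Fl}$.*

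Such a formula was conjectured by Scholze. It is established for good reduction loci of PEL, Hodge and abelian type in [Zh] and [DHKZ2]; minimal compactifications of PEL type are also treated in [Zh]. We first prove it over the basic locus, using rational curves in period domains. We then spread it by a maximum principle: the preimage of any ball in $\mathrm{Fl}$ is affinoid, and its Shilov boundary is basic.

**1.2.** Call $(G,\mathcal G)$ *standard* if $G^{\rm ad}_{\mathbb Q_p}=\prod_w\mathrm{Res}_{F_w/\mathbb Q_p}G_w$ with each $G_w$ split, and $\mathcal G$ corresponds to hyperspecial vertices of the $G_w$. The fields $F_w$ may be wildly ramified.

**Theorem 1.** *If $(G,\mathcal G)$ is standard, the Baily–Borel compactifications have normal projective $O_E$-models in which the complements of the closures of the boundaries form an integral canonical model.*

For the proof, Theorem 0 gives a candidate model as a v-stack. We show that it satisfies a valuative criterion (§5). This gives an integral structure on the canonical bundle, which we prove to be semiample (§6).

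**1.3.** Every pair embeds in a standard one, and this leads to the main result.

**Theorem 2.** *For every $(G,X)$, every prime $p$ and every parahoric $\mathcal G$, an integral canonical model exists. Its members are quasi-projective, and the action of $G(\mathbb A_f^p)$ extends to it. It is smooth if $K_p$ is hyperspecial.*

The hypothesis on the center in 1.0 remains in force. We make no claim about local model diagrams, or about extending maps from healthy regular schemes of dimension greater than one.

**1.4.** Several ingredients adapt ideas of others:

- the approximate Hodge–Tate sections are Scholze's [Sc1];
- enlarging a totally real field is the device of Piatetski-Shapiro, Borovoi and Milne;
- the dimension count in 3.3 is modelled on [GL2];
- viewing an Igusa stack as a descent datum follows D. Kim [Km];
- the splittings of 5.3 come from [PR2];
- the use of Keel's theorem for Witt vector determinants follows [BS].

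## §2. Preliminaries

**2.1. Notations and conventions.** We use the language of [Sc2], [SW] and [FS], over $\operatorname{Spd}k$ unless stated otherwise. Put $d=\dim X$. The field $C$ is the completed algebraic closure of $E$. The letter $C'$ denotes a variable complete algebraically closed field, and $\kappa$ an algebraically closed extension of $k$.

A *valued point* is a map from some $\operatorname{Spa}(C',C'^+)$. It is a *point* if $C'^+=O_{C'}$. Functions are sections of the structure sheaf for the v-topology. We use three standard facts freely:

- a qcqs map which is bijective on valued points is an isomorphism;
- sections of $O^+/p^n$ and qcqs étale spaces over a cofiltered limit of spatial diamonds come from a finite stage;
- classical points meet every nonempty constructible subset of a rigid space.

**2.2. Modifications.** Let $\mathrm{Fl}$ be the Hodge–Tate flag variety and $O(1)$ its anticanonical bundle. A point $y$ of $\mathrm{Fl}$ defines a modification $\mathcal E_y$ of the trivial $G$-bundle on the Fargues–Fontaine curve. The untilt at which it takes place is the *leg*. The map $\mathrm{Fl}\to\mathrm{Bun}_G$ is a v-cover of an open substack $\mathcal B$.

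Let $T$ be perfectoid and $\mathcal E\in\mathcal B(T)$. The legs form an adic space $\mathcal Y_T$, whose diamond is $T\times\operatorname{Spd}\breve E$. The modifications of $\mathcal E$ of the inverse type form a flag bundle $\mathcal F(\mathcal E)\to\mathcal Y_T$. Let $\omega_{\mathcal F}$ be its relative canonical bundle. Put
$$\mathcal R(\mathcal E)=T\times_{\mathcal B}\mathrm{Fl},\qquad \mathcal R_U(\mathcal E)=\mathcal R(\mathcal E)/U$$
for $U\subset G(\mathbb Q_p)$ compact open. The first space is a $G(\mathbb Q_p)$-torsor over an open part of $\mathcal F(\mathcal E)$. The second is étale and partially proper over $\mathcal F(\mathcal E)$. For $\mathcal E=\mathcal E_y$ there is a tautological section $o$.

For $b\in\mathcal B$ we have $\mathcal R_U(\mathcal E_b)=T\times\mathcal M_{b,U}$, where $\mathcal M_{b,U}$ is the local Shimura variety. It covers the period domain $\Omega_b$, which is open in a flag variety $\mathrm{Fl}_b$. The automorphism group $J_b$ of the isocrystal acts on these spaces.

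(2.2.1) The space $\Omega_b$ is geometrically connected [GL2]. So if $y$ is a point, each connected component of the regular, locally noetherian space $\mathcal R_U(\mathcal E_y)$ contains some $og$ with $g\in G(\mathbb Q_p)$.

(2.2.2) In $\mathrm{Fl}_{C'}$, the residue fields on the locus where $\mathcal E_y\cong\mathcal E_{b'}$ have transcendence degree at most $d-\langle2\rho,\nu_{b'}\rangle$ [CS, §4.2]. By inner twisting, the same holds in $\mathrm{Fl}_b$ for $b$ basic. In particular, Gauss points of balls lie in the open basic locus.

**2.3. Shtukas.** Let $\mathrm{Sht}$ be the stack of $\mathcal G$-shtukas bounded by the Hodge cocharacter $\mu$. Let $H$ be the perfect group scheme $R\mapsto\mathcal G(W(R))$. The following facts are in [PR1, §§2–3], [Gl], [GL1], [DHKZ1, §3], [DHKZ2] and [FS].

(2.3.1) The stack $\mathrm{Sht}$ is qcqs and partially proper over $\operatorname{Spd}O_E$. Its generic fibre is $[\mathrm{Fl}/K_p]$, and it maps to $\mathcal B$.

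(2.3.2) Over a point, a shtuka is given by an element $g\in G(W(O_{C'})[1/\xi])$ lying over the local model. We take $g$ to be the matrix of the inverse of Frobenius. Isomorphisms are given by $g\mapsto\varphi(\gamma)g\gamma^{-1}$ with $\gamma\in H(O_{C'})$. The resulting $G$-bundle over $\operatorname{Spd}O_{C'}$ is constant. With $\xi=p$, the same formulas define Witt vector shtukas over perfect $k$-algebras.

(2.3.3) If $g\equiv g'$ modulo $[\varpi]$, with $\varpi$ a pseudo-uniformizer, the associated $G$-bundles have a unique isomorphism $\psi\equiv1$. It is found by iterating $\psi=g^{-1}\varphi(\psi)g'$. We call it *Dwork's isomorphism*.

(2.3.4) The reduced fibre of $\mathcal M_b^{\rm int}=\operatorname{Spd}k\times_{\mathcal B}\mathrm{Sht}$ is the affine Deligne–Lusztig variety $X_\mu(b)$. The formal neighbourhood of a $\kappa$-point is open in $\mathcal M^{\rm int}_{b,\kappa}$. Its generic fibre is dense and geometrically connected.

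(2.3.5) An isocrystal with constant Newton point on a perfect scheme is constant, locally for the pro-étale topology.

**2.4. Germs.** Fix a neat $K^p$. Let $S_U$, $S_U^*$ and $S_U^{\rm tor}$ be the Shimura variety of level $UK^p$, its Baily–Borel compactification and a toroidal compactification. The index $\infty$ denotes the limit over $U$. A *stratum* of $S_U^*$ is either $S_U$ or the union of the boundary components of one dimension. The logarithmic canonical bundle $\omega$ is the pullback of an ample bundle on $S_U^*$.

The canonical $p$-adic local systems are logarithmically de Rham, and correspond to the canonical extensions of the automorphic bundles with connection [DLLZ]. This gives $\pi:S^{\rm tor}_\infty\to\mathrm{Fl}$, with $\pi^*O(1)=\omega$ up to a Tate twist [BP, §4.4]. Write $\mathcal E_x=\mathcal E_{\pi(x)}$.

Let $x:\operatorname{Spa}(R,R^+)\to S_\infty^{\rm tor}$ be log affinoid perfectoid. Over $O\mathbb B^+_{\rm dR,log}(R)\cong B_{\rm dR}^+(R)[[X_1,\dots,X_d]]$, the comparison isomorphism identifies the de Rham torsor with the completion of $\mathcal E_x$ at the leg. The Hodge filtration therefore defines a map from $\operatorname{Spf}O\mathbb B^+_{\rm dR,log}(R)$ to the completion $\widehat{\mathcal F}_o$ of $\mathcal F(\mathcal E_x)$ along $o$. This map is an isomorphism, because the logarithmic Kodaira–Spencer map is one. Inverting it gives the *germ*
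$$e_x:\widehat{\mathcal F}_o\longrightarrow S_U^{\rm tor}.$$
A form $s\in H^0(S_U^*,\omega^n)$ gives a formal section $e_x^*s$ of $\omega_{\mathcal F}^n$. Germs are functorial in the level and in the Shimura pair.

(2.4.1) If a point $x$ lies over a stratum $S'$, then $e_x$ maps into $S'$, and its derivative along the flag variety surjects onto the tangent space of $S'$. Indeed, $e_x$ has these properties for the toroidal stratum of $x$, which is smooth over $S'$ [Pi].

**2.5. Lemma.** *The map $\pi$ and the formal sections $e_x^*s$ descend to $S_\infty^*$. No boundary point is basic.*

*Proof:* A geometric fibre of $S_\infty^{\rm tor}\to S_\infty^*$ is a limit of connected proper rigid varieties. On these, the sections of $O^+/p^n$ are almost constant. So functions on the fibre are constant. As $\omega$ is trivial on the fibre, $\pi$ is constant on it, and then so are the coefficients of $e_x^*s$.

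A boundary point $x$ of $S_\infty^{\rm tor}$ is fixed by a nontrivial unipotent local monodromy $u\in G(\mathbb Q_p)$. The fibre of $\mathcal E_x$ at the leg is that of the de Rham torsor, so $u$ acts trivially on it. Thus $\log u$ is a nonzero section of $\operatorname{ad}\mathcal E_x$ with a zero, and $\mathcal E_x$ is not semistable. ∎

The next lemma uses a familiar monodromy argument, cf. [BST, §2].

**2.6. Lemma.** *There is a quasi-compact open $S^\natural\subset S_{K_p}$ with the following property. Let $L$ be a complete field with algebraically closed residue field and value group commensurable with $\mathbb Z[1/p]$. Then each $L$-point of $\varprojlim_{K^p}S_{K_p}$ maps into $S^\natural$.*

*Proof:* Take the $\ell$-adic local system of a faithful representation, with $\ell\ne p$. Pass to a finite cover on which it is trivial modulo $\ell^2$. By de Jong's theorem, alter this cover to the complement of the horizontal divisor in the generic fibre of a proper strictly semistable pair.

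Near a closed point, let $t_i$ define the vertical and horizontal components, and let $N_i$ be the logarithms of the monodromies around them. By Abhyankar's lemma, inertia at an $L$-point acts through $\exp(\sum v(t_i)N_i)$. So our points satisfy $\sum v(t_i)N_i=0$.

No nonzero relation of this kind has nonnegative coefficients supported on horizontal components, because a punctured disc running into the boundary has infinite monodromy. The nonnegative rational solutions form a polyhedral cone. Hence the horizontal $v(t_i)$ are bounded by a multiple of $v(p)$. Only finitely many cones occur. ∎

**2.7. Passage to a standard pair.** Choose a point with rational coordinates in the facet of $\mathcal G$. Over a sufficiently large finite extension of $\mathbb Q_p$, the group $G$ splits and this point becomes hyperspecial. Let $F$ be a totally real Galois number field whose $p$-adic completions contain that extension.

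Let $G_1$ be the preimage of $G^{\rm ab}$ in $\mathrm{Res}_{F/\mathbb Q}G_F$. We get an embedding $(G,X)\subset(G_1,X_1)$, with the same reflex field and the same connected center. Our point defines a parahoric $\mathcal G_1$, and $(G_1,\mathcal G_1)$ is standard. The group $\mathrm{Gal}(F/\mathbb Q)$ acts on $G_1$ with fixed group $G$. The intersection $G(\breve{\mathbb Q}_p)\cap\mathcal G_1(\breve{\mathbb Z}_p)$ defines a quasi-parahoric $\mathcal G^+$ with identity component $\mathcal G$. Put $K_p^+=\mathcal G^+(\mathbb Z_p)$.

Objects attached to $G_1$ carry the index $1$. For $K^p$ small, there is a neat Galois-stable $K_1^p\supset K^p$ such that $S_{K_p^+}\to S_{1,K_{1,p}}$ is a closed immersion [Ki, 2.1.2]. Then $S_\infty\to S_{1,\infty}$ is injective.

**2.8.** We quote three theorems.

(2.8.1) On a scheme proper over an excellent $\mathbb Z_{(p)}$-scheme, a line bundle is relatively semiample if it is so over $\mathbb Q$ and on each fibre of characteristic $p$ [Wi, 1.2].

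(2.8.2) A nef and big line bundle on a projective $k$-variety is semiample if it is so on all closed subschemes of smaller dimension [Ke].

(2.8.3) For a finite set-theoretic equivalence relation on an affine $k$-scheme of finite type, the ring of functions is finite over the ring of invariants [Ko].

## §3. The Hodge–Tate period map and the basic locus

**3.1. Lemma.** *Let $t_0,\dots,t_r\in H^0(\mathrm{Fl}_{C'},O(e))[u_1,\dots,u_N]$ have no common zero on $\mathbb B^N\times\mathrm{Fl}$. Then there are $U$, $n\ge1$, $c<1$ and $s_i\in H^0(S^*_{U,C'},\omega^{en})[u_1,\dots,u_N]$ such that*
$$|s_i-t_i^n|\le c\max_j|t_j|^n\quad\text{on }\mathbb B^N\times S^*_\infty .$$

*Proof:* By the Ax–Sen–Tate theorem, a function of infinite level can be approximated near any point by functions of finite level. So for $U$ small, the $t_i$ have approximations with relative error at most $|p|$ on the members of a finite affinoid cover of $\mathbb B^N\times S_U^*$.

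These approximations generate a line bundle $\mathcal L$ on a model. We may take this model to be an admissible blow-up $\mathcal T$ of the product of $\mathbb A^N$ with a projective model of $S_U^*$. Modulo $p$, the approximations glue to generating sections of $\mathcal L$.

Descend these data to a finitely generated $\mathbb Z_{(p)}$-subalgebra of $O_{C'}$. There $\mathcal L$ is relatively ample in characteristic $0$ and generated in characteristic $p$. By (2.8.1) it is semiample. The associated contraction $\mathcal T\to\mathcal T'$ has connected fibres. So powers of our sections descend to the reduced fibre of $\mathcal T'$ at $p$, and further powers lift to $\mathcal T'$ by Serre vanishing. ∎

As $\omega$ is ample, the $s_i$ define a finite map to $\mathbb B^N\times\mathbb P^r$. So the locus $\{|t_i|\le|t_0|\}$ is the preimage of the *affinoid* $\{|s_i|\le|s_0|\}$.

**3.2. Proposition.** *a) Let $T$ be affinoid perfectoid over $C$, with a map to $[\mathrm{Fl}/U]$. Assume that $O(1)$ is trivial on the resulting $U$-torsor $T_\infty$. Then $T\times_{[\mathrm{Fl}/U]}[S_\infty^*/U]$ is the functor of continuous homomorphisms out of a Banach $O(T)$-algebra.*

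*b) Let $\mathbb B\subset\mathrm{Fl}_{C'}$ be a closed ball in a big cell. Then $\pi^{-1}(\mathbb B)\subset S^*_{\infty,C'}$ has an affinoid perfectoid profinite cover of countable type on which each function attains its maximum above the Gauss point of $\mathbb B$.*

*Proof:* a) Let $\ell_i$ be a basis of $H^0(\mathrm{Fl},O(1))$. The map $T_\infty\to\mathrm{Fl}$ has coordinates $y_i\in O(T_\infty)$, and $\sum a_iy_i=1$ for suitable $a_i$. Regard the $a_i$ and $y_i$ as variables on a polydisc. Apply 3.1 to $\epsilon\sigma$ and the $\ell_i-y_i\sigma$, where $\sigma=\sum a_i\ell_i$.

As $\epsilon\to0$, this presents $T_\infty\times_{\mathrm{Fl}}S_\infty^*$ as the limit of a cofinal system of affinoid neighbourhoods. The group $U$ acts on the completed colimit $B$ of their rings. Almost descent along $T_\infty\to T$ gives $B=B^U\widehat\otimes_{O(T)}O(T_\infty)$. The required algebra is $B^U$.

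b) Write $\mathbb B=\{|t_i|\le|t_0|\}$ and let $D=\{|s_i|\le|s_0|\}$. The reduction of $D$ has pure dimension $d$, and the $s_i/s_0$ map it finitely to $\mathbb A^r$. So above a Shilov point of $D$, the residues of the $t_i/t_0$ have transcendence degree $d$. Such points therefore map to the Gauss point of $\mathbb B$.

Now take a countable tower of finite normal covers of $D$ which dominates the tower of levels and has perfectoid limit. Shilov points of these covers lie above those of $D$. ∎

**3.3. Proposition.** *Let $b$ be basic and put*
$$\mathcal C=(S_\infty\times_{\mathrm{Fl}}\mathcal M_{b,\infty})/G(\mathbb Q_p)\longrightarrow\Omega_b .$$
*There are a finite extension $L$ of $\breve E$ and a profinite set $\Sigma$ such that $\mathcal C_L=\Sigma\times\Omega_{b,L}$.*

*Proof:* The map is proper by 2.5. The pullback $\mathcal C_U$ of $\mathcal C$ to $\mathcal M_{b,U}$ is a $J_b$-torsor over the basic locus of $S_U$.

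**Step 1. Over quasi-compact opens of $\Omega_b$, the space $\mathcal C$ is a limit of finite étale covers.** Fix a torsion-free compact open $J\subset J_b$. At a classical point of $\mathcal C_U/J$, the Galois representation is potentially semistable. Its monodromy operator vanishes because $b$ is basic. So inertia acts on the $J$-torsor through a finite group, and hence trivially.

By [Ha], the rigid space $\mathcal C_U/J$ is étale locally of the form $\operatorname{Spa}A[1/p]$ with $A$ strictly semistable. On a regular excellent scheme, a cover of a dense open which is unramified along all curves is unramified [KS, 4.1]. So our torsor is $\operatorname{Spa}\widehat A_\infty[1/p]$, where $A_\infty$ is a union of finite étale $A$-algebras $A_i$.

We may assume that the chart has étale coordinates and that its map $f$ to $\Omega_b$ lands in a big cell $\mathbb A^d$. On small balls around classical points, $f$ pulls back one de Rham local system to the other. So $df$ is the Kodaira–Spencer isomorphism there, and by density everywhere.

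Let $f'\in A_i[1/p]^d$ be close to $f$. By Hensel's lemma there is an automorphism $\theta$ of $\widehat A_\infty$, close to the identity, with $f\circ\theta=f'$. For $J'\subset J$ small, the group $\theta J'\theta^{-1}$ preserves $f$, and the quotient by it is étale over $\Omega_b$.

This *vertical action* of $J'$ is intrinsic. It sends $(j,x)$ to the unique point above $f(x)$ in a small ball through $jx$. So for $J'$ small, it is defined on $\mathcal C$ over any given quasi-compact open of $\Omega_b$. The quotients by it are étale and proper, hence finite étale.

**Step 2. If $G_{\mathbb Q_p}$ is quasi-split, $\mathcal C$ is geometrically constant.** We work over a field $C'$ with value group $\mathbb R_{>0}$. Call a point of a variety *maximal* if its residual transcendence degree equals the dimension. Dominant maps preserve maximal points.

On $N=\mathrm{Fl}_b\setminus\Omega_b$, the modifications are non-basic classes $b'$ with trivial Kottwitz invariant. Write $\rho$ as the sum of the Galois orbit sums $\lambda$ of fundamental weights. Each $\langle\lambda,\nu_{b'}\rangle$ is nonnegative. It is a positive integer when the corresponding simple roots do not vanish on $\nu_{b'}$. Hence $\langle2\rho,\nu_{b'}\rangle\ge2$. By (2.2.2), residual transcendence degrees on $N$ are at most $d-2$.

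Fix $m_0\in\Omega_b(C')$, and let $m\in\Omega_b$ be in general position with $m_0$. Let $M_m$ be the variety of maps $c:\mathbb P^1\to\mathrm{Fl}_b$ of a fixed large degree with
$$c(0)=m_0,\qquad c(1)=m,\qquad H^1(c^*T(-3))=0.$$
It is smooth and irreducible, since the space of all maps is irreducible [KP] and the stabilizer of $(m_0,m)$ is connected. Evaluation on $M_m\times(\mathbb P^1\setminus\{0,1\})$ is smooth. By counting transcendence degrees, the open set $M_m^a$ of curves avoiding $N$ contains all maximal points.

The set $M_m^a$ is connected. To see this, join two of its points by a family of irreducible curves sweeping out a dense subset of $M_m$, and take the parameter to be maximal. On the resulting curve, the interior of the path between the two points consists of maximal points of $M_m$.

By Step 1, $\mathcal C$ is constant along each rational curve in $\Omega_b$, also in families. Transport along curves gives a map $M_m^a\times\mathcal C_{m_0}\to\mathcal C_m$. Since $\mathcal C_m$ is profinite, this map does not depend on the curve. By descent along evaluation, $\mathcal C$ is constant outside the Schubert divisors of $m_0$. Sections of finite étale covers extend across divisors. So $\mathcal C$ is constant over $C'$, and hence over $C$.

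**Step 3. End of proof.** For arbitrary $G$, the space $\mathcal C$ embeds in the restriction of $\mathcal C_1$ to $\Omega_b$, by 2.7. By Step 1 and (2.2.1) it is a union of sheets. Thus $\mathcal C_C=\Sigma\times\Omega_{b,C}$ with $\Sigma\subset\Sigma_1$.

Inertia acts on $\Sigma$ and commutes with $J_b$. By Step 1, the group $J_b$ has finitely many orbits on $\Sigma$. Each sheet has open image in $S_U$. So it contains a point above a classical point, and this point is defined over a finite extension of $\breve E$. Hence an open subgroup of inertia fixes $\Sigma$. ∎

## §4. The fibre product formula

**4.1. Theorem.** *There is a v-stack $\mathrm{Igs}^*$, proper over $\mathcal B$ and defined over the residue field of $E$, with $S_\infty^*=\mathrm{Igs}^*\times_{\mathcal B}\mathrm{Fl}$. For each point $x$, the resulting map $\iota_x:\mathcal R(\mathcal E_x)\to S_\infty^*$ has germ $e_x$ at $o$. The strata descend to $\mathrm{Igs}^*$. The construction is functorial in $K^p$, in $G(\mathbb A_f^p)$ and in the Shimura pair.*

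*Proof:* **Step 0. The basic locus.** Until Step 5, all legs are taken over the field $L$ of 3.3, which we assume Galois over $\breve E$. The basic locus of $S_{\infty,L}$ is $(\Sigma\times\mathcal M_{b,\infty,L})/J_b$. This defines $\iota_x$ for every family $x$ of basic points.

Its germ at $o$ is $e_x$. Indeed, the maps $\mathcal M_{b,U}\to S_U$ respect the de Rham local systems, and on $\mathcal M_{b,U}$ the construction of 2.4 gives the projection $T\times\mathcal M_{b,U}\to\mathcal M_{b,U}$.

**Step 1. Continuation of forms.** Let $x\in S^*_\infty(C')$ and $s\in H^0(S_U^*,\omega^n)$. We claim that there is a section $s_x$ of $\omega_{\mathcal F}^n$ on $\mathcal R_U(\mathcal E_x)$ whose germ at each $og$ is $e_{xg}^*s$. It is unique by (2.2.1). So it suffices to construct it on a connected relatively compact open $Y$ containing some $og$.

Choose big cell coordinates centered at $\pi(x)$. Let $\mathbb D_\epsilon$ be the functor $(R,R^+)\mapsto([\epsilon]W(R^+))^d$. It is a perfectoid polydisc in countably many variables. Fontaine's map sends it onto a ball $\mathbb B_\epsilon\subset\mathrm{Fl}$, and maps from affinoid perfectoids to $\mathbb B_\epsilon$ lift to it.

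The limit of the $\mathbb D_\epsilon$ is the origin. So for $\epsilon$ small, the $G$-bundle over $\mathbb D_\epsilon$ is constant on any given compact annulus of legs. We may choose the trivialization to preserve $o$. Since étale spaces spread out from the limit, we obtain for $\epsilon$ small an open immersion $j$ of $\mathbb D_\epsilon\times Y$ into the space $\mathcal R_U$ of this bundle. It preserves legs and the sections $og$, and it is the identity above the origin.

Put $\mathcal V=\mathbb D_\epsilon\times_{\mathrm{Fl}}S_\infty^*$. Let $\mathcal V'\subset\mathcal V$ be the preimage of a basic rational neighbourhood of the Gauss point of $\mathbb B_\epsilon$. Pull back the cover of 3.2 b) to get affinoid perfectoid covers $\tilde{\mathcal V}$ and $\tilde{\mathcal V}'$. The first is a polydisc over the cover of 3.2 b). So the restriction
$$O^\flat(\tilde{\mathcal V})\longrightarrow O^\flat(\tilde{\mathcal V}')\tag{4.1.1}$$
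is an isometry of Banach spaces of countable type.

The target therefore has a basis $(a_i)_{i\in I'}$, as nearly orthonormal as we wish, of which a part $(a_i)_{i\in I}$ is a basis of the source. If it is nearly enough orthonormal, the Teichmüller lifts $[a_i]$ are again bases over our compact annulus of legs.

By Step 0, the form $s$ pulls back to $\tilde{\mathcal V}'\times Y$. Write this pullback as $\sum_{i\in I'}[a_i]f_i$, where the $f_i$ are sections of $\omega_{\mathcal F}^n$ on $Y$. Its germ along $og$ is defined over all of $\tilde{\mathcal V}$, by 2.5. So for $i\notin I$ the germ of $f_i$ at $og$ vanishes, and hence $f_i=0$.

The pullback thus extends to a section $\tilde s$ on $\tilde{\mathcal V}\times Y$. Its germs along all the sections $og'$ are the required ones, since this holds over $\tilde{\mathcal V}'$. Restricting to a point above $x$ gives $s_x$.

**Step 2. The maps $\iota_x$.** By uniqueness, $s\mapsto s_x$ is a ring homomorphism, compatible with changes of level and with $G(\mathbb Q_p)$. Let $m$ be a point of $\mathcal R(\mathcal E_x)$. Over its untilt, take any $t_i$ and $s_i$ as in 3.1, with $N=0$. For $U$ and $\epsilon$ small, we have
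$$|\tilde s_i-t_i(m)^n|\le c\max_j|t_j(m)|^n$$
on $\tilde{\mathcal V}'\times\{m\}$. By (4.1.1), the same inequality holds on $\tilde{\mathcal V}\times\{m\}$.

So the values $s_x(m)$ do not all vanish, and they define a point $\iota_x(m)$ of $S_\infty^*$. The inequality also shows that $\pi(\iota_x(m))$ lies in every ball containing the image of $m$ in $\mathrm{Fl}$. So $\iota_x$ lies over $\mathrm{Fl}$.

**Step 3. Continuity.** Let $T$ be strictly totally disconnected, let $x\in S_\infty^*(T)$, and let $m$ be a section of $\mathcal R(\mathcal E_x)$. We show that $t\mapsto s_{x(t)}(m(t))$ is a section of $\omega_{\mathcal F}^n$ on $T$. We trivialize the line bundle and scale $s$. It then suffices to argue modulo $p^N$ near a point $t$.

Carry out Step 1 relatively over $T$. Take $Y$ partially proper and relatively compact, with $m(t)$ and some $og$ in one component of $Y_t$. The same then holds in nearby fibres $Y_{t'}$. Indeed, the two sections define sections of the top compactly supported $\mathbb F_\ell$-cohomology of $Y/T$. This is an overconvergent étale sheaf with stalks $\mathbb F_\ell[\pi_0(Y_{t'})]$.

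Choose $\mathcal V'$ quasi-compact, basic, and containing the points above the Gauss points of all the balls. Put $\Phi(v)=s_v(j(v,m))$. By Step 0 this is a function on $\mathcal V'$. By Step 1 it is a function on each nearby fibre $\mathcal V_{t'}$.

Modulo $p^N$, its restriction to $\mathcal V_t$ extends to a section $\Phi_1$ over a neighbourhood of $t$. After shrinking, $\Phi_1=\Phi$ on $\mathcal V'$. Applying (4.1.1) in each fibre gives $\Phi\equiv\Phi_1$ modulo $p^{N-1}$ everywhere. As $N$ is arbitrary, $(x,m)\mapsto\iota_x(m)$ is a morphism.

**Step 4. The cocycle condition.** The germ of $s_x$ at $m$ is $e^*_{\iota_x(m)}s$. Indeed, both are now defined over $\tilde{\mathcal V}\times\{m\}$, and they agree over $\tilde{\mathcal V}'\times\{m\}$. By uniqueness, $\iota_{\iota_x(m)}=\iota_x$.

So $\iota$ is a descent datum for $S_{\infty,L}^*$ along $\mathrm{Fl}_L\to\mathcal B$. It preserves the closures of the strata by (2.4.1), and hence the strata.

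**Step 5. Removing $L$.** We show that $\mathrm{Gal}(L/\breve E)$ fixes $\Sigma$. As $\Sigma\subset\Sigma_1$, we may assume that $G_{\mathbb Q_p}$ is quasi-split. An element $\sigma$ acts on $\mathcal R(\mathcal E_x)$ by changing the $L$-structure of the leg. Put $\alpha(x)=\iota_x(\sigma o)$. It suffices to show that $\alpha:S_{\infty,L}\to S_\infty$ is the projection.

Suppose $\alpha(x)=x$. Germs do not involve $L$, so Step 4 and uniqueness give $\iota_x\circ\sigma=\iota_x$. Then $\alpha$ is the projection on the image of $\iota_x$. At each finite level this image is open. So $\alpha$ is the projection on the geometric component of $x$.

Take a maximal torus in a Borel subgroup of $G_{\mathbb Q_p}$. The dominant representative of $\mu$ is defined over $E$. By [KMS, 1.2.5], this local pair comes from a special pair. By the reciprocity law, each Hecke translate $x$ of the corresponding special point has, for a suitable $U$, a crystalline image $x_0\in S_U(\breve E)$.

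So $\mathcal E_{x_0}\cong\mathcal E_b$ over $\operatorname{Spd}\breve E$ for some $b$, which gives a point $m_0\in\mathcal M_{b,U}(\breve E)$. Varying the leg while keeping $m_0$ fixed gives a connected curve through $o$ and $\sigma o$. The crystalline and de Rham comparisons are compatible, so along this curve $e_x$ is the constant map $x_0$. Hence so is $\iota_x$ at level $U$. By connectedness, $\iota_x$ also induces the tautological identification of the $U$-torsors above $m_0$ and $x_0$. Thus $\alpha(x)=x$. These translates meet all geometric components.

We may therefore take $L=\breve E$. Finally, $\iota$ is characterized by its germs. This gives both the descent to $E$ and the functoriality. ∎

Let $\mathrm{Igs}\subset\mathrm{Igs}^*$ be the open stratum.

**4.2. Corollary.** *Let $R$ be a perfect $k$-algebra with a map $\operatorname{Spd}R\to\mathcal B$. Assume that its pullback to $\operatorname{Spd}R\times\operatorname{Spd}C$ lifts to $[\mathrm{Fl}/U]$ as in 3.2 a). Put $\mathcal W=\mathrm{Igs}^*\times_{\mathcal B}\operatorname{Spd}R$. Then there is a perfect $R$-algebra $A$ such that the sections of $\mathcal W$ over $\operatorname{Spa}(R',R'^+)\to\operatorname{Spd}R$ are the $R$-homomorphisms $A\to R'^\circ$.*

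*Proof:* Let $A$ be the ring of power-bounded functions on $\mathcal W$. Choose an orthonormal basis $(c_i)$ of $C$ over $\breve{\mathbb Q}_p$. The functions bounded by $1$ on $\operatorname{Spa}(R',R'^+)\times\operatorname{Spd}\breve{\mathbb Q}_p$ form the ring $W(R'^\circ)$. So each function on the quasi-compact sheaf $\mathcal W\times\operatorname{Spd}C$ is a uniformly convergent sum $\sum f_ic_i$ with $f_i\in W(A)[1/p]$.

The supremum norm on $W(A)[1/p]$ is the $p$-adic norm, since at a fixed point of $\mathcal W$ we can choose legs with $|p|$ arbitrarily small. Hence the ring of all functions on $\mathcal W\times\operatorname{Spd}C$ is the perfectoid ring $W(A)\widehat\otimes C$.

The Banach algebra of 3.2 a) maps to this ring. We get maps in both directions between $\mathcal W\times\operatorname{Spd}C$ and the functor defined by $W(A)\widehat\otimes C$. Both composites fix all functions, so the maps are inverse isomorphisms. Now descend along $\operatorname{Spd}C\to\operatorname{Spd}k$. ∎

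## §5. The points of characteristic $p$

**5.1.** Put $\mathcal X=\mathrm{Igs}^*\times_{\mathcal B}\mathrm{Sht}$. It is defined over $O_E$, it has proper diagonal, and its generic fibre is $[S_\infty^*/K_p]$.

For a perfect $k$-algebra $R$, let $Z(R)$ be the groupoid of Witt vector shtukas over $R$, together with a lift of $\operatorname{Spd}R\to\mathcal B$ to $\mathrm{Igs}^*$. By 4.2, the fibre of $\mathrm{Igs}^*$ at $b$ is given by an affine perfect scheme $I^b$. So
$$Z(\kappa)=\coprod_b\,[(X_\mu(b)\times I^b)(\kappa)/J_b].$$
By (2.3.2) and 4.2, a point of $\mathcal X$ extends uniquely to $\operatorname{Spd}O_{C'}$. It thus has a *specialization* in $Z(\kappa)$, where $\kappa$ is the residue field of $C'$. We call $z\in Z(\kappa)$ *good* if it maps to $\mathrm{Igs}$. The formal neighbourhood $\widehat{\mathcal M}_z\subset\mathcal M_{b,\kappa}^{\rm int}$ maps to $\mathcal X_\kappa$.

**5.2. Proposition.** *a) A good $z$ has no nontrivial automorphism. The map $\widehat{\mathcal M}_z\to\mathcal X_\kappa$ is an open immersion, and the points of its image are those which specialize to $z$.*

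*b) A point of $\varprojlim_{K^p}S_{K_p}$ with values in a complete discretely valued field has good specialization.*

*Proof:* a) The maps $\mathcal M_{b,U}\to S_U$ defined by $z$ are étale, as their germs are isomorphisms. By descent, $\operatorname{Spd}\kappa\to\mathrm{Igs}_\kappa$ is separated and étale. Hence so is $\mathcal M_{b,\kappa}^{\rm int}\to\mathcal X_\kappa$. In particular $\mathrm{Aut}(z)\subset J_b$ is discrete. It fixes a lattice, so it is finite.

To show that it is trivial we may pass to $G_1$, and so assume that $G_{\mathbb Q_p}$ is quasi-split. Let $j\in\mathrm{Aut}(z)$ and choose a maximal torus $T_j$ of $J_b$ containing it. By [KMS, 1.1.17], $T_j$ has a cocharacter in the Hodge class whose Galois average is $\nu_b$.

The associated flag is fixed by $T_j$. It is weakly admissible: Harder–Narasimhan filtrations are $T_j$-stable, and on $T_j$-stable subisocrystals the Hodge and Newton numbers agree. So it lifts to some $m\in\mathcal M_{b,\infty}$, and $jm=mg$ for some $g\in G(\mathbb Q_p)$ of the same order as $j$. Then $g$ fixes a point of $S_\infty$. It is therefore conjugate to a torsion element of $G(\mathbb Q)$ lying in a conjugate of $K^p$. By neatness $g=1$, and so $j=1$.

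A separated étale map to $\operatorname{Spd}O_{C'}$ has a unique section through each section above the residue field. Indeed, after taking the product with an auxiliary perfectoid field, the base becomes an open disc. The section extends near the origin, and then everywhere by the Frobenius of the auxiliary field. So each point specializing to $z$ lifts uniquely to $\widehat{\mathcal M}_z$. This proves a).

b) After extending the field, the point lifts to a point $x$ of the full tower over a perfectoid field $L$ as in 2.6. Above each Frobenius translate of the leg, the fibre of $\mathcal R_{K_p}(\mathcal E_x)$ is a rigid space over a copy of $L$. The map $\iota_x$ sends it to $\varprojlim_{K^p}S_{K_p}$. By 2.6 and the density of classical points, it lands in $S^\natural$.

Geometrically, $x$ defines a point of $I^b(O_{C'})$. For a classical $m\in\mathcal M_{b,K_p}$ we get a map $\operatorname{Spd}O_{C'}\times\{m\}\to S_{K_p}^*$. The Frobenius translates of the leg converge to the point above the residue field of $C'$. So the image of that point lies in the closure of $S^\natural$, which misses the boundary. ∎

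**5.3. Frames.** From here through 7.1, $(G,\mathcal G)$ is standard.

Number the embeddings of the fields $F_w$ into $C$ from $1$ to $r$. The $i$-th embedding gives a component $\mu_i$ of $\mu^{\rm ad}$, and a map $W(O_{C^\flat})\otimes O_{F_w}\to O_C$ whose kernel has a generator $\xi_i$. Put $t_i=\mu_i(\xi_i)$, with signs normalized as in (2.3.2).

Let $L$ be a finite splitting field, and let $\xi_L$ generate the kernel of $W(O_{C^\flat})\otimes O_L\to O_C$. We take the $\xi_i$ to be norms of $\xi_L$. Then $t_1\cdots t_r$ lifts to the element $t=N_{L/\mathbb Q_p}\mu(\xi_L)$ of $G$. With the usual choice of $\xi_L$, all these elements are congruent to constants modulo some $[\varpi]$. For $h\in H^r$ put
$$g(h)=h_1t_1h_2t_2\cdots h_rt_r .$$
We read this in $G$ by moving the $t_i$ to the right and replacing their product by $t$.

A *splitting* of a shtuka is a factorization of its adjoint modification into modifications of types $\mu_i$ along the $\xi_i$. Splittings are parametrized by an iterated flag bundle. It is proper and surjective over the local model, and isomorphic to it in characteristic $0$. Over a valuation ring with algebraically closed fraction field, an element $g$ with a splitting has the form $g(h)h'$ with $h'\in H$. It is thus isomorphic to some $g(h'')$.

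By (2.3.3), the $G$-bundle of $g(h)$ over $H^r\times\operatorname{Spd}O_C$ is pulled back from $H^r$. Moreover $h$ trivializes $O(1)$. So 4.2 gives an affine perfect scheme $\tilde Z=\operatorname{Spec}A$ over $H^r$, together with maps $\tilde Z\to Z$ and
$$\mathfrak Z=\operatorname{Spf}\,(W(A)\widehat\otimes O_C)\longrightarrow\mathcal X_{O_C}.$$
Let $\tilde S$ be the generic fibre of $\mathfrak Z$. Each $z\in\tilde Z(R)$ has a *constant lift* $\operatorname{Spa}(W(R)\widehat\otimes C)\to\tilde S$. The image of $q:\tilde S\to S^*_{K_p,C}$ is pro-constructible and contains all classical points. So *$q$ is surjective on valued points*.

Let $M$ be the module attached to a shtuka by the representation $\operatorname{Lie}\mathcal G^{\rm ad}$. A splitting gives lattices $\varphi^*M=M_0,\dots,M_r=M$. Put
$$\mathcal N=\bigotimes_i\det\frac{M_i}{M_i\cap M_{i-1}}\otimes\Big(\det\frac{M_{i-1}}{M_i\cap M_{i-1}}\Big)^{-1}.$$
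This is a line bundle on $\mathfrak Z$. On $\tilde S$ it is $q^*\omega^2$. On $\tilde Z$ it is the relative determinant $\det(M:\varphi^*M)$ of [BS], which is defined on $Z$.

**5.4. Proposition.** *Let $V\supset k$ be a valuation ring with fraction field $\kappa$, and let $z_1,z_2\in Z(V)$. Every isomorphism $\gamma$ between them over $\kappa$ extends to $V$.*

*Proof:* Choose a splitting of $z_1$, transport it by $\gamma$, and extend it over $V$. So we may assume that $z_1,z_2\in\tilde Z(V)$ and that $\gamma\in H(\kappa)$ respects the splittings. As $\tilde Z$ is separated, we only need to prove that $\gamma\in H(V)$.

The Newton points are constructible on $\operatorname{Spec}V$. So the chain of primes breaks into finitely many steps of rank one, and intervals on which both Newton points are constant. On such an interval $\gamma$ extends by (2.3.5). We may therefore assume that $V$ has rank one.

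**Step 1. Lifting $\gamma$.** Let $x_1,x_2:B=\operatorname{Spa}(W(V)\widehat\otimes C)\to\tilde S$ be the constant lifts. Let $w$ be the valued point of $B$ with field $W(\kappa)\widehat\otimes C$ whose valuation ring is the preimage of $V$. Let $\mathbb D$ be the polydisc of all $\eta\in H^r$ with $\eta\equiv1$ modulo $[\varpi]$. It acts on $\tilde S$: we replace $h$ by $h\eta$, and transport the point of $\mathrm{Igs}^*$ by Dwork's isomorphism.

That $\gamma$ respects the splittings means that $r$ successive elements lie in parabolic subgroups modulo the reductions of the $\xi_i$. Take $|\varpi|$ close to $1$. Multiplying these elements in turn by elements congruent to $1$ modulo $[\varpi]$, we make them lie in the parabolics modulo the $\xi_i$ themselves.

This gives $\eta\in\mathbb D(w)$ and an isomorphism $\tilde\gamma\equiv\gamma$ between the shtukas of $\eta x_1(w)$ and $x_2(w)$, over the underlying point of rank one. By the uniqueness in (2.3.3), it is an isomorphism in $\mathcal X$. We must show that each coordinate of $\tilde\gamma$ is integral at $w$.

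**Step 2. An estimate.** Let $\tilde S_U\to\tilde S$ be the cover of level $U$. The space $\tilde S_\infty\times_{S^*_\infty}\tilde S_\infty$ is Zariski closed in the affinoid perfectoid $\tilde S_\infty\times\tilde S_\infty$. On it, the two shtukas are identified by a matrix with power-bounded coordinates.

Approximate one of these coordinates, to within $|\varpi|$, by a function $f$ on some $\tilde S_U\times\tilde S_U$. Then $|f|\le1$ at each pair of points with the same image in $S_U^*$. Let $S'\subset S_U^*$ be the stratum of $x_2(w)$, and let $Q$ be a quasi-compact open of $S'$ containing the valued points above $x_2(w)$. We claim:

(∗) *There is $\epsilon>0$ such that $|f|\le1$ at each pair of points whose images lie in $Q$ at distance at most $\epsilon$.*

Move the first point of the pair by $\eta=(u_i([\tau]))$. Here the $u_i$ parametrize the root groups transversal to the parabolics of the $\mu_i$, and $\tau$ is a small vector with $d$ coordinates.

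Dwork's isomorphism $\psi$ acts on the fibre at the leg through $\varphi(\psi)=1+O(|\tau|^p)$. So the Hodge flag moves by an invertible, block triangular linear function of $\tau^\sharp$, up to $O(|\tau|^2)$. By 4.1 and (2.4.1), the image of the point moves inside $S'$ by $\Lambda\tau^\sharp+O(|\tau|^2)$, where $\Lambda$ has a right inverse. All bounds are uniform above $Q$, by quasi-compactness.

So any small polydisc of vectors $\tau$ covers a ball of fixed radius in $S'$. Indeed, after rescaling, the equations to be solved reduce to independent linear equations modulo a pseudo-uniformizer. Finally, $f$ varies by less than $1$ when $\tau$ is small enough. This proves (∗).

**Step 3. End of proof.** The maps $\eta x_1$ and $x_2$ send $B\times\mathbb D$ into the closure of the stratum. This is because $w$ is Zariski dense in $B$ and the strata descend to $\mathrm{Igs}^*$.

On the finite étale cover of $B\times\mathbb D$ of level $U\times U$, consider the constructible set where both images lie in $Q$, their distance is at most $\epsilon$, and $|f|>1$. By (∗) it has no point of rank one. By quantifier elimination for valued fields, its image in $B$ is constructible, and again has no point of rank one.

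Now $w$ is the limit, for the constructible topology, of the tensor products of $|\cdot|_V^s$ with $|\cdot|_{C^\flat}$ as $s\to0$. These have rank one. So the image does not contain $w$, and $f$ is integral at our valued point. ∎

Let $\mathrm{ZR}(\kappa)$ be the space of valuation rings of $\kappa$ containing $k$.

**5.5. Corollary.** *Each $z\in Z(\kappa)$ extends uniquely to every $V\in\mathrm{ZR}(\kappa)$. For each $m$, the resulting modules $M/p^m$ form a locally free $W_m(O)$-module on $\mathrm{ZR}(\kappa)$.*

*Proof:* Take a constant lift of $z$, and let $V$ be nontrivial. As $q$ is surjective, $z$ extends over some extension $V'\subset\kappa'$ of $V$. By 5.4, this extension is described by a unique coset in $H(\kappa')/H(V')$.

Take $\kappa'$ sufficiently saturated. Modulo $p^m$ the coset is definable, and it is invariant under all automorphisms of the valued field $\kappa'$ over $\kappa$. So it is defined over $\kappa$. By model completeness it contains a $\kappa$-point. These points can be chosen compatibly in $m$, which gives the extension over $V$.

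Fix $\gamma\in H(\kappa)$. The set of $V$ for which $\gamma$ represents the extension modulo $p^m$ has open preimage in the pullback of $\tilde S$ to the valued points above our constant lift. This pullback is a quasi-compact v-cover. So the set is open. ∎

## §6. Semiampleness

**6.0.** Let $k\subset k_1\subset\kappa$ be algebraically closed fields, with $\kappa$ of transcendence degree $n$ over $k_1$, and let $z\in Z(\kappa)$. The valuations trivial on $k_1$ form the limit of the normal projective $k_1$-varieties $Q$ with $\overline{k_1(Q)}=\kappa$. By 5.5, any finite part of the data attached to $z$ is defined on the perfection of some $Q$. We pass to larger $Q$ without comment, and we treat $\mathcal N$ as a $\mathbb Q$-line bundle.

Let $\delta(z)$ be the transcendence degree over $k_1$ of the point of $X_\mu(b)\times I^b$ defined by $z$.

**6.1. Lemma.** *Let $n=1$ and put $h=\deg\mathcal N$. Then $h\ge0$, and each quotient bundle of $M/p$ has degree at least $-h/(p-1)$.*

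*Proof:* The degrees of the quotients of $M/p$ are bounded below. Choose $c$ such that $M_a=p^{ca}\varphi^{a*}M$ lies between $p^{2ca}M$ and $M$ for all $a\ge 1$.

The generic filtration $p^iM+M_a$ extends to a filtration with locally free quotients, by properness of the Demazure resolution [BS]. These quotients are generically quotients of $M/p$. Hence $\deg\det(M:M_a)\ge-O(a)$. On the other hand,
$$\deg\det(M:M_a)=(1+p+\dots+p^{a-1})h+O(a).$$
So $h\ge0$.

Let $M'$ be the kernel of a map from $M$ onto a quotient of $M/p$ of degree $e$. The same argument applies to $M'$, and $\deg\det(M':\varphi^*M')=h+(p-1)e$. ∎

**6.2. Proposition.** *The bundle $\mathcal N$ is nef on $Q$. If $\delta(z)=n$, then $\mathcal N^n>0$.*

*Proof:* Nefness follows from 6.1, applied to specializations of $z$.

Call a prime divisor $D$ a *jump* if the Newton point changes along it. We first show that jumps satisfy
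$$\mathcal N^{n-1}\cdot D\le c\,\mathcal N^n\tag{6.2.1}$$
for some $c$. In the affine scheme of Frobenius matrices of $M$, the strictly more special Newton polygons form a closed invariant subset. Choose a function which vanishes on it but not at $z$. Its translates span a finite-dimensional representation of some $\mathrm{GL}(W_m)$. So some bundle associated with $M/p^m$ has a nonzero section vanishing along $D$.

Restrict to a curve on which $\mathcal N$ has degree $h$. By 6.1, the twist of $M/p$ by a line bundle of degree $h/(p-1)+\epsilon$ is ample. On the perfection it is therefore globally generated. As $M/p$ has degree $0$, it has a flag whose graded pieces have degree $O(h+\epsilon)$.

So the associated bundle is filtered by line bundles of degree $O(h+\epsilon)$, with constants independent of the curve. Hence $D$ has degree at most $ch$ on each curve on which the section is not identically zero. Use complete intersection curves for ample classes tending to $\mathcal N$. This gives (6.2.1).

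Now let $\delta(z)=n>0$, and argue by induction on $n$. Let $f$ be a nonconstant rational function. The induction hypothesis over the algebraic closure of $k_1(f)$ shows that $\mathcal N^{n-1}$ has positive degree on the polar divisor of $f$. Suppose that $\mathcal N^n=0$. Then $\mathcal N^{n-1}$ has degree $0$ on all jumps.

If the point of $I^b$ is nonconstant, some function on $I^b$ gives a nonconstant $f$. By (2.3.5), all its poles are jumps. This is a contradiction.

Otherwise the point of $X_\mu(b)$ is nonconstant. It defines a nonconstant map from $Q$ to a Witt vector Grassmannian, that is, a family of lattices $M'$ in a constant isocrystal. Put $\mathcal N'=\det(M':\varphi^*M')$. This is $p-1$ times the pullback of the ample bundle of [BS]. So $\mathcal N^{n-1}\cdot\mathcal N'>0$. But by (2.3.5), the difference $\mathcal N-\mathcal N'$ is supported on jumps. Hence $\mathcal N^n=\mathcal N^{n-1}\cdot\mathcal N'$, again a contradiction. ∎

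For general $z$, the bundle $\mathcal N$ is pulled back from a subfield of transcendence degree $\delta(z)$. So *$\mathcal N$ is numerically trivial if and only if $\delta(z)=0$*.

**6.3. Lemma.** *For some finite extension $L$ of $E$, the variety $S_{K_p,L}^*$ has a normal projective $O_L$-model $\mathcal P$ with reduced geometric special fibre $P$, and with the following property. Some power of $\omega^2$ extends to a line bundle on $\mathcal P$ which agrees with the same power of $\mathcal N$ at all valued points of $\tilde S$.*

*Proof:* By 5.4, all lifts to $\tilde S$ of a valued point $x$ define the same lattice in $\omega_x^2$. The norm of a local generator therefore lies in the divisible hull of the value group of $x$. So some local generator of a power of $\omega^2$ generates the corresponding lattice at $x$.

The locus where it does so has open preimage under $q$, and is therefore open. Finitely many such generators define a line bundle on a model. By the reduced fibre theorem, the model can be chosen as stated. ∎

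We denote this $\mathbb Q$-line bundle again by $\mathcal N$. A valued point of $S^*_{K_p,C}$ gives, after an extension, an object of $Z(V)$, where $V$ is its residual valuation ring. The closed fibre of this object is its *closed specialization*.

**6.4. Lemma.** *The closed specialization of a valued point depends only on its center in $P$. So it defines maps $\zeta$ from $P(\kappa)$ to the isomorphism classes of $Z(\kappa)$.*

*Proof:* Let $y\in P(\kappa)$, and extend scalars to a field $C'$ with residue field $\kappa$. The tube of $y$ is connected. Let $D$ be a connected affinoid in it. At a point of $D$, all residual valuations trivial on $\kappa$ are centered at $y$. So $\mathcal N$ is trivial on the space of these valuations, and $\delta=0$ over $\kappa$.

It follows that closed specializations are constant along specializations in $D$. Consider an invariant of objects of $Z$ which is locally constant on $q^{-1}(D)$ for the constructible topology. It descends to a locally constant function on $D$, and is therefore constant.

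Apply this first to the Newton point $b$. By (2.3.5) we then get, pro-étale locally, a map to $X_\mu(b)\times I^b$ whose values are $\kappa$-points. Its first component is locally constant, and so is constant modulo $J_b$. After fixing that component, the second one is defined up to a compact group. Invariant functions on $I^b$ separate the orbits of this group, and each of them gives a locally constant invariant. So the specialization takes a single value $z$ on the tube.

The valued points with closed specialization $z$ form a pro-constructible set. It contains all classical points of the constructible set of valued points centered at $y$. So it contains that whole set. ∎

**6.5. Proposition.** *The bundle $\mathcal N$ is semiample on $\mathcal P$.*

*Proof:* By (2.8.1), it suffices to treat $P$. Let $\Gamma\subset P\times P$ be the equivalence relation defined by $\zeta$. Let $P^\times$ be the $\mathbb G_m$-torsor of a power of $\mathcal N^{-1}$. Isomorphisms in $Z$ similarly define an equivalence relation $\Gamma^\times$ on $P^\times$.

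Both relations are pro-constructible, because $\tilde Z\times_Z\tilde Z$ is an affine scheme. By 5.4 and 6.4, their projections satisfy the valuative criterion of properness. So they are closed, with proper projections.

We prove that $\mathcal N$ is semiample on each reduced closed $P'\subset P$, by induction on the dimension. Let $Q$ be a component of the normalization of $P'$, and let $z$ be the image under $\zeta$ of its geometric generic point.

If $\delta(z)=\dim Q$, then $\mathcal N$ is semiample on $Q$, by 6.2, (2.8.2) and induction.

Otherwise, an alteration of $Q$ maps onto a normal projective variety $Q_1$ of dimension $\delta(z)$, and $\mathcal N$ is pulled back from $Q_1$. By induction, $\mathcal N$ is semiample on a multisection. Semiampleness descends along proper surjections onto normal varieties. So $\mathcal N$ is semiample on $Q_1$, and hence on $Q$.

Let $\bar P$ be the resulting contraction of the normalization of $P'$. By 6.2, the fibres of the contraction lie in classes of $\Gamma$, and no curve of $\bar P$ lies in a class. So $\Gamma$ induces a finite equivalence relation on $\bar P$. Likewise, $\Gamma^\times$ induces a finite homogeneous equivalence relation on the affine cone over $\bar P$, once all vertices are declared equivalent.

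By (2.8.3), the invariant sections of some power of $\mathcal N$ have no common zero on $\bar P$. They take equal values at any two points of the normalization above one point of $P'$. So suitable $p$-powers of them descend to $P'$. ∎

## §7. The existence of integral canonical models

**7.1. The proof of Theorem 1.** Take $L/E$ Galois in 6.3. Let $\mathcal S_L^*$ be the contraction of $\mathcal P$ defined by $\mathcal N$. It again satisfies 6.3.

On any model dominating it, the contracted curves are those with $\delta=0$. This condition is Galois invariant, because $\mathcal X$ is defined over $O_E$. So $\mathrm{Gal}(L/E)$ acts on $\mathcal S^*_L$. Let $\mathcal S_K^*$ be the quotient. It is normal and projective over $O_E$. Let $\mathcal S_L$ and $\mathcal S_K$ be the complements of the closures of the boundaries.

**Step 1. Geometric points.** Specializations of boundary points are not good, and constant lifts of objects which are not good lie on the boundary. So $\zeta$ maps $\mathcal S_L(\kappa)$ onto the set of good classes in $Z(\kappa)$.

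The fibres of $\zeta$ are finite, because $\mathcal N$ is now ample. By 5.2 a) and (2.3.4), the union of the tubes of a fibre is connected. So this map is bijective.

In particular, inertia acts trivially on $\mathcal S_L(\kappa)$. Hence $\mathcal S_L\to\mathcal S_K\otimes O_L$ is a finite universal homeomorphism, and the two schemes have the same v-sheaf.

**Step 2. The shtuka.** Sections of powers of $\mathcal N$ on $\mathcal S_L^*$ pull back to generating sections on $\mathfrak Z$. They define a map $\mathfrak Z\to\widehat{\mathcal S}_L^*$. Let $\mathfrak Z^\circ$ be the preimage of $\widehat{\mathcal S}_L$. It is a v-cover of $\widehat{\mathcal S}^{\diamond}_{K,O_C}$, because $q$ is surjective and valuations on the special fibre of a flat model lift to characteristic $0$.

Two points of $\mathfrak Z^\circ$ have the same image in $\widehat{\mathcal S}^\diamond_{K,O_C}$ if and only if they are isomorphic in $\mathcal X_{O_C}$. In characteristic $0$ this is clear. In characteristic $p$ they are elements of $\tilde Z(O_{C'})$. By Step 1, their images agree exactly when they are isomorphic in $Z(C')$. By 5.4 this means that they are isomorphic in $Z(O_{C'})$. By (2.3.2) this is the same as being isomorphic in $\mathcal X$.

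The isomorphism is unique by 5.2 a), and $\mathcal X$ has proper diagonal. So the two fibre products of $\mathfrak Z^\circ$ with itself coincide. We obtain a monomorphism $\widehat{\mathcal S}^\diamond_{K,O_C}\to\mathcal X_{O_C}$.

It agrees with its Galois conjugates on a closed subsheaf containing the generic fibre, which is dense. So it descends to a qcqs monomorphism
$$\widehat{\mathcal S}^{\diamond}_K\longrightarrow\mathcal X .$$
Composing with $\mathcal X\to\mathrm{Sht}$ proves (b).

**Step 3. The other axioms.** Let $z\in\mathcal S_K(k)$. By Step 1 and 5.2 a), the preimage of the open subsheaf $\widehat{\mathcal M}_z$ is the v-sheaf of the completion of $\mathcal S_K$ at $z$. Its map to $\widehat{\mathcal M}_z$ is qcqs. It is bijective on points, because each point of $\mathcal X$ lifts to $\mathfrak Z$. Both sides are partially proper, so it is an isomorphism. This proves (c).

Axiom (a) follows from 5.2 b) and the properness of $\mathcal S_K^*$.

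The bundle $\mathcal N$ is compatible with changes of $K^p$ and with $G(\mathbb A_f^p)$. So the transition maps and the Hecke action extend to finite maps. By (c) and the full faithfulness theorem [SW, 18.4.1], these induce isomorphisms of completed strict local rings. They are therefore étale. ∎

**7.2. The proof of Theorem 2.** We use the notation of 2.7. Let $\mathcal S_1$ be the model given by Theorem 1 for $(G_1,\mathcal G_1)$. Let $\mathcal S^+$ and $\mathcal S_K$ be the normalizations of $\mathcal S_1$ in $S_{K_p^+}$ and $S_{K_p}$. They are finite over $\mathcal S_1$. So they are quasi-projective, and they inherit axiom (a) and the action of $G(\mathbb A_f^p)$.

Put $\Delta=K_p^+/K_p$. The stack $\mathrm{Sht}$ is a $\Delta$-torsor over an open and closed part of the stack of $\mathcal G^+$-shtukas [DHKZ1, §3]. Put
$$\mathcal X^\circ=\mathcal X\times_{\mathcal X_1}\widehat{\mathcal S}_1^\diamond .$$
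We claim that the proper map $\mathcal X^\circ/\Delta\to\widehat{\mathcal S}_1^\diamond$ is a closed immersion.

Take two points of $\mathcal X^\circ$ and an isomorphism $\gamma$ between their images in $\mathcal X_1$. Its conjugates under $\mathrm{Gal}(F/\mathbb Q)$ are isomorphisms between the same two objects. By 5.2 a), they all equal $\gamma$. So $\gamma$ comes from a unique isomorphism of $\mathcal G^+$-shtukas. This isomorphism matches the two points of $\mathrm{Igs}$, because $S_\infty\to S_{1,\infty}$ is injective. The claim follows.

All points of $\mathcal X^\circ$ have good specialization. By 5.2 a) and (2.3.4), the generic fibre of $\mathcal X^\circ/\Delta$ is dense, and the part of $S_{K_p^+}$ in the tube of any geometric point of $\mathcal S_1$ is empty or connected. The second property shows that $\mathcal S^+\to\mathcal S_1$ is radicial.

So $\widehat{\mathcal S}^{+\diamond}$ is also a closed subsheaf of $\widehat{\mathcal S}_1^\diamond$. It has the same dense generic fibre as $\mathcal X^\circ/\Delta$. Hence
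$$\mathcal X^\circ/\Delta=\widehat{\mathcal S}^{+\diamond}.$$

Thus $\mathcal X^\circ$ is a $\Delta$-torsor over $\widehat{\mathcal S}^{+\diamond}$, which agrees with $S_{K_p}\to S_{K_p^+}$ on the generic fibre. Such a finite étale cover of the v-sheaf of a normal model comes from a finite étale cover of the model, namely the normalization [DHKZ1, §2]. So $\mathcal X^\circ=\widehat{\mathcal S}_K^\diamond$.

Axioms (b) and (c), and the étaleness of the transition maps, now follow as in 7.1. If $K_p$ is hyperspecial, $\widehat{\mathcal M}_z$ is the v-sheaf of a power series ring over $O_{\breve E}$ [It]. So $\mathcal S_K$ is smooth, by (c) and [SW, 18.4.1]. ∎
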